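\documentclass[a4paper,10pt]{article}
\usepackage[hmargin=30mm,vmargin=32mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mir}{\mathcal{M}}
\newcommand{\X}{\operatorname{X}(K,q,p)}

\begin{document}
\title{\Large\bf An asymptotically sharp upper bound theorem\\ for cubical spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsection*{\centering Abstract}

{\em
The upper bound problem asks how many faces a sphere with a given number of vertices can have. We show that the largest number of facets of a cubical $d$-sphere with at most $n$ vertices, $d\geq 3$, is $(3^{2m-d}\,8^{-m}+o(1))\,n^2$, where $m=\lfloor (d-1)/2\rfloor$. We also find the exact leading term for the faces of every dimension $k\geq (3d-1)/4$, and for all faces if $d\leq 4$. The results hold for every closed PL manifold.

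As a consequence, in dimensions $d\geq 5$ there is no cubical counterpart of the cyclic polytopes: for large $n$, no sphere maximises all face numbers at once. The extremal spheres are assembled from orbits of a cyclic shift, and almost every pair of their vertices lies in a common cube.
}

\medskip\noindent
\textbf{MSC 2020:} {\bf 52B05}; 57Q15; 05E45; 05B10

\medskip\noindent
\textbf{Keywords:} cubical sphere, upper bound theorem, cubical $h$-vector, difference cycle, mirror complex, cyclotomy

\section{Introduction}

Once the number of vertices of a cell complex is fixed, its topology and the shape of its cells limit the number of its faces. For simplicial spheres the limit is known exactly. By the upper bound theorem of McMullen and Stanley \cite{McM,Sta}, the boundary of a cyclic polytope has the largest possible number of faces in all dimensions simultaneously.

For spheres made of cubes, any two of which meet in a common face, the corresponding problem has been open since the 1990s. Its history is as follows.

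\begin{itemize}
\item Babson, Billera and Chan \cite{BBC} constructed {\em neighbourly cubical spheres}. Their number of facets exceeds their number of vertices by a polylogarithmic factor. Kalai conjectured that these face numbers are the largest possible \cite[Conjecture 4.2]{BBC}.
\item Joswig and Ziegler \cite{JZ} constructed neighbourly cubical polytopes, and found a $3$-sphere with $64$ vertices which violates the conjecture.
\item Avvakumov and Hubard \cite{AH} obtained cubical $d$-spheres with $n$ vertices and $\Omega(n^{5/4})$ facets for all $d\geq 3$. By counting diagonals (see also Klee \cite{Klee}) they give the upper bounds $n(n-1)/2^d$ in general and $n^2/24$ for $d=3$, and they raise the question of a subquadratic bound.
\end{itemize}

The spheres of \cite{AH}, like the earlier fat spheres of Eppstein, Kuperberg and Ziegler \cite{EKZ}, are long cylinders with two caps. Every layer of such a cylinder has its own vertices, so most pairs of vertices never meet in a face. An extremal sphere cannot afford this.

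We take the remedy from the combinatorial Seifert fibred spaces of Burton and Spreer \cite{BS}. These are unions of {\em difference cycles}, that is, orbits of a cyclic shift of the vertices. Their main part is the product of a circle and a surface, with fibres which are labelled cyclically and glued to each other with shifts. The topological type is then adjusted by pieces which need no further vertices. Here we glue the fibres of cubical cylinders with shifts so that they run through vertex cycles of essentially co-prime lengths. Two neighbouring fibres then need quadratically many steps to repeat a pair of vertices. The topology is kept spherical by pieces which need only a bounded number of further vertices.

Throughout, $d\geq 3$ is fixed, $e:=d-1$ and $m:=\lfloor e/2\rfloor$. We write $f_k$ for the number of $k$-dimensional faces and define constants $\gamma_{d,k}$ by
\begin{equation}\label{eq:gamma}
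\sum_k \gamma_{d,k}\,t^k=\Big(\frac{1+t}{3}\Big)^{d-2m}\Big(\frac{2t+t^2}{8}\Big)^m .
\end{equation}

\begin{theorem}\label{thm:ubt}
Let $M$ be the $d$-sphere, or any other closed PL $d$-manifold. Let $1\leq k\leq d$, and assume that $k\geq (3d-1)/4$ or $d\leq 4$. Then the maximum of $f_k$ over all cubical complexes homeomorphic to $M$ with at most $n$ vertices is
$$(\gamma_{d,k}+o(1))\,n^2 .$$
In particular, for $d=3,4,5,6,\ldots$ the maximum number of facets is asymptotic to $n^2/24$, $n^2/72$, $n^2/192$, $n^2/576,\ldots$
\end{theorem}

The upper bound is short and is proved in Section~\ref{sec:upper}. Its sharpness is a special case of the following result.

\begin{theorem}\label{thm:real}
Let $u_0,\ldots,u_e$ be real numbers such that
\begin{enumerate}[(i)]
\item $u_0=0$, $u_i=u_{e-i}$ for all $i$, and $3\sum_i 2^iu_i\leq 1$;
\item $u_0\leq u_1\leq\ldots\leq u_m$.
\end{enumerate}
Then there are cubical PL $d$-spheres $X_n$ with at most $n$ vertices such that, coefficientwise,
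$$\lim_{n\to\infty}\frac1{n^2}\sum_k 2^kf_k(X_n)\,t^k=(1+2t)\sum_i u_i\,t^i(1+t)^{e-i}.$$
\end{theorem}

Every limit of this kind has the stated form with numbers satisfying (i), see Remark~\ref{rem:converse}. Condition (ii) is the asymptotic form of the non-negativity of Adin's cubical $g$-vector, which is conjectured for cubical polytopes \cite{Adin,BBC,AKN}. If it holds for spheres, then Theorem~\ref{thm:real} describes all their face vectors up to an error of $o(n^2)$.

\medskip
Knowing the exact constants, we can show that Kalai's conjecture cannot be repaired by substituting some other family for the neighbourly cubical spheres.

\begin{theorem}\label{thm:nomax}
Let $d\geq 5$ and let $n$ be sufficiently large. Among the cubical $d$-spheres with at most $n$ vertices, none has both the largest number of edges and the largest number of facets.
\end{theorem}

Two questions are left open. For $d\geq5$ and $k<(3d-1)/4$, Theorem~\ref{thm:real} shows that the maximum of $f_k$ has order $n^2$, but we do not determine the constant. Moreover, we do not claim that our spheres are polytopal, and the maximum for convex cubical polytopes may well be smaller.

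\section{Preliminaries}

\subsection{Cube complexes and diagonals}

Let $I=[0,1]$. A {\em cube complex} is obtained from finitely many unit cubes by identifying faces isometrically, in such a way that every cube is embedded. It is called {\em cubical} if any two of its cubes are disjoint or meet in a common face. In a $d$-manifold, the cubes of dimensions $d$ and $e$ are the {\em facets} and the {\em ridges}. An interval $[x,y]$ with integer ends is always subdivided into unit edges.

Two vertices are {\em cofacial} if they lie in a common cube. A {\em diagonal} is a cube of positive dimension together with an ordered pair of opposite vertices, its {\em ends}.

\begin{lemma}\label{lem:diag}
A cube complex is cubical if and only if every diagonal is determined by its ends.
\end{lemma}

\begin{proof}
A face of a cube which contains two opposite vertices is the whole cube, so the condition is necessary. Conversely, assume the condition and let two cubes $C,C'$ have the common vertex set $U\neq\emptyset$. Any two elements of $U$ span the same face in $C$ and in $C'$. Choose $u,v\in U$ at maximal distance in $C$. Suppose that some $w\in U$ differs from both in one coordinate. Changing this coordinate of $u$ gives a vertex of the face spanned by $u$ and $w$, hence an element of $U$, which is further away from $v$. This is impossible, so $C\cap C'$ is the face spanned by $u$ and $v$.
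\end{proof}

From PL topology \cite[Chapters 2 and 3]{RS} we use the existence of collars and Newman's theorem: the closed complement of a PL $d$-ball in a PL $d$-sphere is a PL ball. Consequently, the closed complement of a compact PL $d$-manifold in a closed one is again a PL manifold. Note also that the graph of a cubical sphere of dimension at least two is bipartite, since its cycle space is generated by squares.

\subsection{Face numbers}

For a cube complex $X$ and a simplicial complex $K$ we put
$$F_X(t):=\sum_k2^kf_k(X)\,t^k,\qquad f_K(t):=\sum_{\tau\in K}t^{|\tau|},$$
where the empty face of $K$ is included. If $X$ is cubical, then $F_X$ is the sum of the polynomials $f_K$ over all vertex links $K$.

Now let $X$ be cubical with at most $n$ vertices and homeomorphic to a closed $d$-manifold $M$. Its {\em short cubical $h$-vector} \cite{Adin} is defined by $F_X(t)=\sum_ih_it^i(1+t)^{d-i}$. It is the sum of the $h$-vectors of the vertex links. These links are homology spheres, and so their $h$-vectors are non-negative and symmetric \cite[Chapter II]{Sta}. Moreover, $F_X(-1/2)=\chi(M)$, and $F_X(1)\leq n^2$ by Lemma~\ref{lem:diag}. Hence
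\begin{equation}\label{eq:h}
h_i=h_{d-i}\geq0,\qquad h_0\leq n,\qquad \sum_i(-1)^ih_i=2^d\chi(M),\qquad \sum_i2^{d-i}h_i\leq n^2 .
\end{equation}

\subsection{Mirror complexes}

Let $K$ be a simplicial complex with vertex set $V$. Its {\em mirror complex} $\Mir(K)$ consists of those faces of the cube $I^V$ whose set of free coordinates belongs to $K$. It is connected and all its vertex links are copies of $K$. The next lemma is the fissuring argument of Babson, Billera and Chan \cite{BBC}.

\begin{lemma}\label{lem:mirror}
Let $K$ be the boundary of a simplicial $e$-polytope. Then there is a cubical PL $d$-sphere which is the union of two subcomplexes $A^-$ and $A^+$, both connected PL $d$-manifolds, with $A^-\cap A^+=\partial A^\pm=\Mir(K)$.
\end{lemma}

\begin{proof}
If the polytope is a simplex, then $\Mir(K)=\partial I^d$ bounds a facet of $\partial I^{d+1}$. Otherwise move the vertices into general position, pick a vertex $w$, and let $K'$ be the boundary of the convex hull of the other vertices. The faces of $K$ not containing $w$ form a ball $T\subset K'$, and $K=\partial(T*w)$.

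By induction there is a sphere for $K'$. Insert $\Mir(K')\times I$ between its two halves. The result is a cubical PL sphere containing the PL $d$-manifold $A^-:=\Mir(T)\times I=\Mir(T*w)$, whose boundary is $\Mir(K)$. Let $A^+$ be its closed complement. Both parts are connected because their common boundary is.
\end{proof}

\subsection{Cyclotomic classes}\label{sec:cyc}

Let $r>1$ divide $q-1$. The cosets of the group of $r$-th powers in $\F_q^\times$ are the {\em cyclotomic classes} of index $r$. Let $\psi$ be a multiplicative character of order $r$, and let $g$ be a monic polynomial with $l$ distinct roots which is not an $r$-th power. Weil's bound states that $|\sum_x\psi(g(x))|\leq(l-1)\sqrt q$ \cite[Theorem 5.41]{LN}. Expanding indicator functions in powers of $\psi$ gives a standard consequence: for distinct $y_1,\ldots,y_l\in\F_q$, the number of $x$ for which each $x+y_i$ lies in a prescribed class is $q/r^l+O_l(\sqrt q)$.

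\section{Proof of the upper bound in Theorem~\ref{thm:ubt}}\label{sec:upper}

\begin{lemma}\label{lem:upper}
Let $M$ and $k$ be as in Theorem~\ref{thm:ubt}, and let $X$ be cubical and homeomorphic to $M$ with at most $n$ vertices. Then $f_k(X)\leq\gamma_{d,k}n^2+O(n)$. If $d\geq5$ and $f_d(X)\geq(\gamma_{d,d}-o(1))n^2$, then $f_1(X)=o(n^2)$.
\end{lemma}

\begin{proof}
Write $\sum_k2^k\gamma_{d,k}t^k=\sum_ih_i^*t^i(1+t)^{d-i}$. By (\ref{eq:gamma}) this polynomial has the value $1$ at $t=1$. The vector $h^*$ vanishes except for its middle entries, which are proportional to $(1,1)$ for odd $d$ and to $(1,2,1)$ for even $d$. If $d\leq4$, then (\ref{eq:h}) forces $h=\xi h^*+O(n)$ with $\xi\leq n^2$, and the bound follows for all $k$.

Now let $j:=d-k\leq(d+1)/4$, and put
$$\alpha(s):=\frac12\left[\binom{d/2+s}{j}+\binom{d/2-s}{j}\right],\qquad\beta(s):=2^{d/2}\cosh(s\ln2).$$
With $s_i:=|d/2-i|$, the symmetry of $h$ gives $2^kf_k=\sum h_i\alpha(s_i)$ and $\sum h_i\beta(s_i)\leq n^2$. For $\mu:=2^k\gamma_{d,k}$ and $\Delta:=\mu\beta-\alpha$ we obtain
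\begin{equation}\label{eq:gap}
\mu n^2-2^kf_k\geq\sum_ih_i\Delta(s_i),\qquad\qquad\sum_ih_i^*\Delta(s_i)=0 .
\end{equation}

We claim that $\alpha/\beta$ is non-increasing for $s\geq0$. Let $E_l$ be the $l$-th elementary symmetric function of the numbers $1/(d/2-i)$, $0\leq i<j$. Then $\alpha(s)=\binom{d/2}{j}\sum_lE_{2l}s^{2l}$. By convexity,
$$E_1\leq\int_{(d+1)/2-j}^{(d+1)/2}\frac{dx}{x}\leq\ln2 .$$
Since $(l+1)E_{l+1}\leq E_1E_l$, the sequence $l!\,E_l/(\ln2)^l$ is non-increasing. Thus, if $\alpha_l$ and $\beta_l$ denote the coefficients of $s^{2l}$, then $\alpha_l/\beta_l$ is non-increasing. For $0\leq s\leq t$ this yields
$$\alpha(s)\beta(t)-\alpha(t)\beta(s)=\sum_{l<l'}(\alpha_l\beta_{l'}-\alpha_{l'}\beta_l)(s^{2l}t^{2l'}-t^{2l}s^{2l'})\geq0,$$
which is the claim. In particular, $\Delta=\beta\cdot(\mu-\alpha/\beta)$ is non-decreasing from any point at which it is non-negative.

\medskip
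{\bf Case 1:} $d$ is odd. By (\ref{eq:gap}) we have $\Delta(1/2)=0$. Hence all $\Delta(s_i)$ are non-negative and $2^kf_k\leq\mu n^2$.

\medskip
{\bf Case 2:} $d$ is even. By (\ref{eq:gap}) we have $\Delta(1)=-\Delta(0)$, and by the claim this number is non-negative. Using the alternating sum in (\ref{eq:h}),
$$\sum_ih_i\Delta(s_i)\geq\Delta(1)\Big(\sum_{i\neq d/2}h_i-h_{d/2}\Big)\geq-\Delta(1)\,2^d|\chi(M)| .$$

Finally, let $k=d\geq5$. Then $\alpha=1$, so $\Delta$ is strictly increasing. Also $s_1>1/2$ in Case 1 and $s_1>1$ in Case 2. Both estimates therefore improve by a positive multiple of $h_1$. If $f_d\geq(\gamma_{d,d}-o(1))n^2$, it follows that $h_1=o(n^2)$, and hence $2f_1=dh_0+h_1=o(n^2)$.
\end{proof}

\begin{remark}\label{rem:converse}
Suppose that $n^{-2}\sum h_ix^i$ converges along a sequence of cubical spheres. By (\ref{eq:h}) the limit is symmetric and vanishes at $0$ and at $-1$. It therefore equals $(1+x)\sum u_ix^i$, where the $u_i$ satisfy condition (i) of Theorem~\ref{thm:real}. Then $F_X/n^2$ converges to the polynomial stated there.
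\end{remark}

\section{A $3$-parameter family of cube complexes}

In this section we define the complexes $\X$ used to prove Theorem~\ref{thm:real}. The simplicial sphere $K$ determines the proportions of the face numbers, $q$ is the number of vertex cycles, and $6p$ is their approximate length. We begin with the tools which control the topology.

\subsection{Local modifications}\label{sec:local}

A {\em chain} in a cubical PL $d$-manifold is a sequence $R_0,C_1,R_1,\ldots,C_l,R_l$ of distinct ridges and distinct facets, where $R_{i-1}$ and $R_i$ are opposite faces of $C_i$. It is the image of $I^e\times P$, $P=[0,l]$, under a map which is injective on the interior. The product structure defines an isomorphism $R_0\to R_l$, the {\em transport} of the chain.

Let $D$ be a cubical disc whose boundary consists of $P$ and a second path $P'$ with the same ends. Then $I^e\times P$ and $(\partial I^e\times D)\cup(I^e\times P')$ are complementary balls in $\partial(I^e\times D)$. Replacing the interior of the first by the interior of the second preserves the PL type. The new chain $I^e\times P'$ has the same end ridges and the same transport as the old one. The first two of the following four operations are of this kind.

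\medskip\noindent
{\bf Padding} (known as pillowing in mesh generation). Take $D=P\times I$. Every new diagonal has a new vertex as an end. The old vertices which are cofacial with a given new vertex lie in at most two consecutive facets of the chain, and the union of two such facets is embedded. By Lemma~\ref{lem:diag} the result is cubical, and no two old vertices become cofacial. The ridges of the new chain, other than its ends, consist of new vertices and are pairwise disjoint. Two of their vertices are cofacial only if they lie in equal or consecutive ridges.

\medskip\noindent
{\bf Fans.} Let $l$ be even. Assume that the $R_i$ are pairwise disjoint and that no vertex of $R_{2i}$ is cofacial with a vertex of $R_{2i+2}$. Let $D$ consist of the squares $(z,2i,2i+1,2i+2)$, where $z$ is a new vertex. The new chain has length two, and the only new vertices are those of its middle ridge $I^e\times\{z\}$, the {\em apex}. Every new diagonal has an end in the apex or joins some $R_{2i}$ to $R_{2i+2}$. By Lemma~\ref{lem:diag} the result is cubical.

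\medskip\noindent
{\bf Connected sums.} Remove the interior of a facet from each of two cubical manifolds, the second of which is a PL sphere, and identify the boundaries of these facets. This preserves the PL type of the first manifold. The result is cubical, since a diagonal with both ends in the common boundary lies in that boundary.

\medskip\noindent
{\bf Folds.} In a cube complex which is a closed PL $d$-manifold, let $C$ and $C'$ be facets which intersect in exactly a ridge $R$. Delete the interior of the ball $C\cup C'$ and identify the two halves of its boundary by the reflection in $R$. An outer collar of the boundary turns into a ball, namely a regular neighbourhood of a flat $e$-disc in $\mathbb R^d$. So the PL type is preserved. A fold need not preserve the property of being cubical.

\subsection{Chains with prescribed ends}

\begin{lemma}\label{lem:wires}
Let $A$ be a connected oriented cubical PL $d$-manifold with boundary. Let $\varphi_j:R_j\to R_j'$ be orientation-reversing isomorphisms between ridges in $\partial A$, all of these ridges being distinct. By connected sums with cubical PL spheres and paddings, which leave $\partial A$ unchanged, we can create chains from $R_j$ to $R'_j$ with transport $\varphi_j$, no two of which share a facet.
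\end{lemma}

\begin{proof}
{\em Turning.} The seven squares
$$0451,\quad1562,\quad2673,\quad3780,\quad4569,\quad6789,\quad0498$$
form a cubical disc $B$ with boundary $0123$. The first four form a strip from the side $04$ of the last square to its side $08$, which transports $0$ to $0$. Thus the sphere $\partial(B\times I^{d-1})$ has a facet $0498\times I^{d-2}$, two adjacent ridges of which are joined by a chain outside this facet. The transport fixes the intersection of the two ridges. By a connected sum with this sphere, a chain can therefore enter a given facet through one ridge and leave it through any adjacent ridge. Hence every path of distinct facets in the dual graph can be converted into a chain.

\medskip
{\em Twisting.} In the standard grid in $\mathbb R^d$, a turn from direction $\mathbf x$ to direction $\mathbf y$ acts on the cross-section by the rotation $\mathbf x\mapsto\mathbf y\mapsto-\mathbf x$. Consider the path of grid cubes with steps
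$$\mathbf e_1,\ \mathbf e_2,\ \mathbf e_3,\ \mathbf e_1,\ -\mathbf e_2,\ \mathbf e_1,\ -\mathbf e_3,\ \mathbf e_1 .$$
It returns to the row in which it started. Its first three turns map $(\mathbf e_2,\mathbf e_3)$ to $(\mathbf e_3,-\mathbf e_2)$, and the remaining turns cancel in pairs.

We can make any chain pass through a grid without changing its transport. To do so, form the connected sum with $\partial([0,9]^{d+1})$ at one facet of the chain, so that this facet is replaced by the rest of the belt $\partial([0,9]^2)\times[4,5]^{d-1}$. The above detour then changes the transport by a quarter turn in any chosen coordinate plane of $I^e$. Quarter turns generate all orientation-preserving symmetries of $I^e$. Since the transport between two boundary ridges always reverses the orientation of $\partial A$, it can be adjusted to $\varphi_j$.

\medskip
{\em Several chains.} We build the chains one at a time, and call a facet {\em free} if it belongs to none of the completed chains. We maintain that the free facets are connected in the dual graph and that every unused boundary ridge lies in a free facet. Choose a path of free facets from $R_j$ to $R_j'$, convert it into a chain, adjust its transport, and pad it. The connected sums replace facets by balls and so preserve connectivity. After padding, the facets of $\partial I^e\times D$ are free. They are connected because $e\geq2$, and they contain all side ridges of the unpadded chain. Hence both properties persist.
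\end{proof}

\subsection{Construction of the family}\label{sec:constr}

Let $K$ be the oriented boundary of a simplicial $e$-polytope with vertex set $V$. We assume that $K$ has disjoint facets $\sigma$ and $\sigma'$ which are not joined by an edge, and we fix an orientation-preserving bijection $\theta:\sigma\to\sigma'$. Let $r$ be the smallest odd integer with $r\geq f_K(1)/2+2^e$.

Let $q\equiv1\bmod r$ be a large power of $2$. Then $N:=(q-1)/r\geq3$ is odd. Let $a\in\F_q^\times$ have order $N$. For a map $\lambda:V\to\F_q$ and $\tau\subseteq V$ we write $\lambda(\tau):=\sum_{i\in\tau}\lambda(i)$. The following lemma is an instance of Wilson's cyclotomic method \cite{Wil}.

\begin{lemma}\label{lem:lambda}
If $q$ is sufficiently large, there is a map $\lambda:V\to\F_q$ with the following properties.
\begin{enumerate}[(i)]
\item The $\lambda(i)$, $i\in V$, are linearly independent over $\F_2$, and $\lambda(\theta i)=a\lambda(i)$ for $i\in\sigma$.
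\item Let $\rho,\rho'\in\Z_N$, and let $\tau,\tau'$ be non-empty faces with $a^\rho\lambda(\tau)=a^{\rho'}\lambda(\tau')$. Assume that $|\tau|\equiv|\tau'|\bmod2$, or that one of the two faces lies in $\sigma'$. Then either $(\rho,\tau)=(\rho',\tau')$ or, possibly after exchanging the two pairs, $\tau'\subseteq\sigma$, $\tau=\theta\tau'$ and $\rho'=\rho+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We assign a cyclotomic class of index $r$ to every non-empty face. For $\emptyset\neq\tau\subseteq\sigma$, the faces $\tau$ and $\theta\tau$ share a class which no other face receives. Among the remaining faces, those whose cardinalities have equal parity receive different classes. By Euler's formula there are at most $(f_K(1)+1)/2$ faces of either parity, so there are enough classes. If (i) holds and each $\lambda(\tau)$ lies in its assigned class, then (ii) follows.

We choose the values $x=\lambda(i)$ one at a time. We first treat the vertices $i\in\sigma$, setting $\lambda(\theta i):=ax$ at the same time, and then the vertices outside $\sigma\cup\sigma'$. For every face $\tau\ni i$ whose other vertices have been treated, $x+\lambda(\tau\setminus i)$ must lie in a given class. This covers all faces, since those in $\sigma'$ are correct automatically and no face meets both $\sigma$ and $\sigma'$. The elements $\lambda(\tau\setminus i)$ are distinct by independence. By Section~\ref{sec:cyc}, the number of suitable $x$ tends to infinity with $q$. To preserve independence it suffices that $x$, $ax$ and $(1+a)x$ avoid the span of the earlier values. This excludes at most $3\cdot2^{|V|}$ elements.
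\end{proof}

\noindent
{\bf The bases.} Let $W:=\F_q\times\Z_2$ and $\omega:=(0,1)\in W$. For $\rho\in\Z_N$ let $Y_\rho$ be the complex with vertex set $W$ whose cubes of {\em type} $\tau\in K$ are the cosets of the span of the edge directions $(a^\rho\lambda(i),1)$, $i\in\tau$. By Lemma~\ref{lem:lambda}(i), every component of $Y_\rho$ is a copy of $\Mir(K)$, and its vertices have distinct first coordinates.

The cubes of type $\sigma$ are called {\em entrances} and those of type $\sigma'$ {\em exits}. Each of these two families partitions $W$. Translation by $\omega$ takes every exit $Q$ of $Y_\rho$ to an entrance $Q':=Q+\omega$ of $Y_{\rho+1}$, and this is a bijection between exits and entrances.

We orient $Y_\rho$ as follows. The edges which leave a vertex $(v,\pi)$ in the directions of a positively ordered facet of $K$ form a frame of sign $(-1)^\pi$. This is consistent, because crossing an edge reverses one vector of the frame and changes $\pi$. Since $\theta$ preserves orientation, each translation $Q\to Q'$ reverses it.

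\medskip\noindent
{\bf The shifts.} Let $U_\rho\subset\F_q$ be the $\F_2$-span of the $a^\rho\lambda(i)$, $i\in\sigma'$. By Lemma~\ref{lem:lambda}(i) we have $U_0\cap U_1=\{0\}$. For $\rho=0,1$ let $s_\rho:\F_q\to\{0,\ldots,q-1\}$ be a function whose level sets are the cosets of $U_\rho$. Then $s:=s_0+qs_1$ is injective with values below $q^2$. Put $\Lambda:=(q^2)!$, let $p\equiv1\bmod\Lambda$ be large, and set
$$p_v:=p+\Lambda s(v),\qquad v\in\F_q .$$
The $p_v$ are pairwise co-prime. Indeed, a common prime factor of two of them divides their difference and hence $\Lambda$, whereas $p_v\equiv1\bmod\Lambda$. Define
$$b_0(v):=3+3(p-N)+3\Lambda s_0(v),\qquad b_1(v):=3+3\Lambda qs_1(v),\qquad b_\rho(v):=3\quad(2\leq\rho<N).$$
Each $b_\rho(v)$ is a positive odd multiple of $3$, and $\sum_\rho b_\rho(v)=3p_v$. The function $b_\rho$ is constant on every exit $Q$ of $Y_\rho$, and we call its value the {\em shift} of $Q$. For $\rho\in\Z$ define $c_\rho(v)$ by $c_0=0$ and $c_{\rho+1}=c_\rho+b_{\rho\bmod N}$. Thus $c_{\rho+N}(v)=c_\rho(v)+3p_v$. Finally, let $L:=3p(p-2)$. For large $p$ every shift $b$ satisfies
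\begin{equation}\label{eq:L}
b<L\qquad\text{and}\qquad L+b<3p^2 .
\end{equation}
Until the end of Lemma~\ref{lem:count}, implied constants may depend on $K$ and $q$ but not on $p$.

\medskip\noindent
{\bf The labels.} Take disjoint cylinders $Y_\rho\times[-1,L+1]$, $\rho\in\Z_N$. We write their vertices as $(\rho;v,\pi;x)$ and call $x$ the {\em height}. The vertices with $0\leq x\leq L$ are the {\em main vertices}. They receive the {\em label}
\begin{equation}\label{eq:label}
\big(v,\quad\pi+x\bmod2,\quad x+c_\rho(v)\bmod3p_v\big).
\end{equation}
All other vertices, including those added below, are {\em extra vertices}, and each has a label of its own. Raising the height by one permutes the labels (\ref{eq:label}) in $q$ cycles, of lengths $6p_v$. Hence the cubes above a face of $Y_\rho$ run along a cubical analogue of a difference cycle.

\medskip\noindent
{\bf The sphere $S$.} We complete the cylinders to a cubical PL sphere in three steps.

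\begin{enumerate}
\item Cap every component of every cylinder with copies of $A^-$ and $A^+$ from Lemma~\ref{lem:mirror}. This gives a collection of spheres. On each of them $\pi+x$ extends to a proper $2$-colouring of the graph. Orient each lower cap so that it induces the chosen orientation on its boundary.

By padding single facets, create two disjoint facets in the interior of each lower cap. Use these to join the lower caps in a row by connected sums, compatibly with orientations and colours. This is possible because a transposition of two coordinates of $I^d$ changes only the orientation, while a reflection in one coordinate changes both orientation and colours. We now have a single sphere, in which the lower caps form a connected oriented manifold $A$.

\item By Lemma~\ref{lem:wires}, join $Q\times\{-1\}$ to $Q'\times\{-1\}$ for every exit $Q$ by a chain in $A$ whose transport is the translation by $\omega$. Extend each chain by the facet $Q\times[-1,0]$ and pad the extended chain. We call the vertices created by this last padding {\em private} to $Q$.

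\item Let $Q$ be an exit with shift $b$. Extend its chain along the two cylinders so that it runs from $R_0=Q\times\{b\}$ to $R_l=Q'\times\{0\}$. Its ridges are
$$R_i=Q\times\{b-i\}\ \ (0\leq i\leq b),\qquad R_{b+1},\ldots,R_{l-2}\ \text{ (private)},\qquad R_{l-1}=Q'\times\{-1\},\qquad R_l ,$$
and they are pairwise disjoint. The colouring of step 1 extends to the present sphere, as no edge has been removed. Since $b$ is odd, corresponding vertices of $R_0$ and $R_l$ have the same colour, so $l$ is even.

The ends $R_b$ and $R_{l-1}$ of the padded part thus have odd indices. By the properties of padding, no vertex of $R_{2i}$ is cofacial with a vertex of $R_{2i+2}$. We may therefore apply a fan, whose apex we call $Z_Q$. The fans for different exits do not interfere: their chains share no facet, and the vertices of $R_0,R_2,\ldots,R_{l-2}$ lie on no other of these chains.
\end{enumerate}

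The result is a cubical PL $d$-sphere $S$. Its number of extra vertices does not depend on $p$.

\medskip\noindent
{\bf The complex $\X$.} For every exit $Q$ with shift $b$, the sphere $S$ contains a chain which descends along $Q\times[b,L]$, passes through $Z_Q$, and ascends along $Q'\times[0,L-b]$. Its middle ridge is $Z_Q$. We delete the interiors of all these chains and identify the two halves of the boundary of each by the reflection in $Z_Q$. The resulting space is $\X$. On vertices, the identifications are
\begin{equation}\label{eq:glue}
(\rho;v,\pi;x)\sim(\rho+1;v,\pi+1;x-b_\rho(v)),\qquad b_\rho(v)\leq x\leq L,
\end{equation}
and they preserve labels.

\section{The topological type and the face numbers of $\X$}

Theorem~\ref{thm:real} rests on three facts.

\begin{enumerate}
\item Diagonals of $S$ with equally labelled ends are identified or deleted in $\X$ (Lemmas~\ref{lem:paths} and~\ref{lem:pairs}).
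\item The identifications can be carried out as a sequence of folds (Lemma~\ref{lem:sphere}).
\item $\X$ has $6qp+O(1)$ vertices, and all but $O(p)$ of its cubes come from the cylinders (Lemma~\ref{lem:count}).
\end{enumerate}

We establish them in this order and then deduce the three theorems. An edge $\{w\}\times[x,x+1]$ between two main vertices is called {\em vertical}.

\begin{lemma}\label{lem:paths}
The pairs (\ref{eq:glue}) are the edges of a disjoint union of paths, and the vertex sets of these paths are the classes of equally labelled main vertices. Vertical edges with equal labels are identified in $\X$.
\end{lemma}

\begin{proof}
Fix a label $(v,\eta,z)$ and regard $z$ as an integer. The main vertices with this label are
$$(\rho\bmod N;\,v,\eta+x_\rho;\,x_\rho),\qquad x_\rho:=z-c_\rho(v),$$
for those $\rho\in\Z$ with $0\leq x_\rho\leq L$. As $x_\rho$ is strictly decreasing, these $\rho$ form an interval, and (\ref{eq:glue}) joins exactly the consecutive ones. The $\rho$ with $0\leq x_\rho\leq L-1$ also form an interval, and the vertical edges above consecutive ones are exchanged by a reflection. The labels of a vertical edge show which end is the lower one, so this proves the last statement.
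\end{proof}

\begin{lemma}\label{lem:pairs}
The two ends of a diagonal of $S$ have different labels. If two different diagonals of $S$ have the same ordered pair of labels, then they are vertical edges or they are exchanged by the reflection in some $Z_Q$.
\end{lemma}

\begin{proof}
Since $S$ is cubical, a diagonal is determined by its ends. So there is nothing to prove if both ends are extra.

\medskip
{\bf Case 1:} {\em exactly one end $u$ is extra.} We list the main vertices which are cofacial with $u$. If $u$ is a cylinder vertex of height $-1$ or $L+1$, they lie in one layer of one component of a cylinder, and so their labels are different. Otherwise $u$ is private to some exit $Q$ or lies in $Z_Q$. Then they lie in $Q\times[0,b]$ or in $Q'\times\{0\}$. Since $b<3p_v$ for all $(v,\pi)\in Q$, the only equal labels among these are those of corresponding vertices of $Q\times\{b\}$ and $Q'\times\{0\}$. A private vertex is not cofacial with any vertex of $Q\times\{b\}$, because $b\geq3$. For $u\in Z_Q$ the two diagonals in question are exchanged by the reflection.

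\medskip
{\bf Case 2:} {\em both ends are main.} The diagonal comes from a cylinder or from a fan. Its ends are
$$(\rho;v,\pi;x)\quad\text{and}\quad(\rho;\tilde v,\pi+|\tau|;x+\varepsilon),\qquad\tilde v=v+a^\rho\lambda(\tau).$$
In a cylinder, $\tau\in K$ and $|\varepsilon|\leq1$. In a fan, $\tau\subset\sigma'$, $|\varepsilon|=2$, and both heights lie in $[1,b_\rho(v)]$. As all $c_\rho$ are divisible by $3$, the pair of labels determines
\begin{equation}\label{eq:data}
a^\rho\lambda(\tau),\qquad|\tau|+\varepsilon\bmod2,\qquad\varepsilon\bmod3 .
\end{equation}
In particular, the two labels differ. Now take a second diagonal with the same labels, and with data $\rho',\tau',\varepsilon',\pi',x'$.

Suppose first that $\tau=\emptyset$. Then $\tau'=\emptyset$ and $\varepsilon'\equiv\varepsilon\bmod6$ by (\ref{eq:data}), so $\varepsilon'=\varepsilon$. If $|\varepsilon|=1$, both diagonals are vertical edges. Otherwise we may assume that $\varepsilon=2$. Then $x+c_\rho(v)$ lies in $[c_\rho(v),c_{\rho+1}(v))$. These $N$ intervals are disjoint modulo $3p_v$. So the first label determines $\rho$ and $x$, and hence $\pi$, and the diagonals coincide.

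Now suppose that $\tau\neq\emptyset$, and hence $\tau'\neq\emptyset$. If neither diagonal comes from a fan, then (\ref{eq:data}) gives $\varepsilon=\varepsilon'$ and $|\tau|\equiv|\tau'|\bmod2$. Otherwise one of the two faces lies in $\sigma'$. In both cases Lemma~\ref{lem:lambda}(ii) applies. It shows that $|\tau|=|\tau'|$, so $\varepsilon=\varepsilon'$ by (\ref{eq:data}), and it leaves two possibilities.

\begin{itemize}
\item $(\rho,\tau)=(\rho',\tau')$. The two labels give $x\equiv x'$ modulo $3p_v$ and modulo $3p_{\tilde v}$, and hence modulo $3p_vp_{\tilde v}\geq3p^2$. By (\ref{eq:L}) we get $x=x'$. Then $\pi=\pi'$, and the diagonals coincide.
\item $\rho'=\rho+1$, $\tau'\subseteq\sigma$ and $\tau=\theta\tau'$. The first diagonal lies above an exit $Q$, whose shift is $b=b_\rho(v)=b_\rho(\tilde v)$. The labels give $x\equiv x'+b$ modulo $3p_vp_{\tilde v}$. So $x=x'+b$ by (\ref{eq:L}), and $\pi'=\pi+1$. The second diagonal is not from a fan, since $\tau'\not\subset\sigma'$. Hence $|\varepsilon|\leq1$, the first diagonal lies in $Q\times[b,L]$, and the reflection in $Z_Q$ maps it to the second. \qedhere
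\end{itemize}
\end{proof}

\begin{lemma}\label{lem:sphere}
$\X$ is a cubical PL $d$-sphere.
\end{lemma}

\begin{proof}
We treat the exits one at a time. For an exit $Q$ with shift $b$, first fold the two facets at $Z_Q$. Then fold $Q\times[b+x,b+x+1]$ onto $Q'\times[x,x+1]$ for $x=0,\ldots,L-b-1$. Each of these pairs shares the ridge created by the preceding fold, and no facet is used twice.

We check inductively that each fold is admissible. All identifications preserve labels, and the vertices of any cube have different labels by Lemma~\ref{lem:pairs}. So all cubes remain embedded. For the same reason, the two facets about to be folded can have a common vertex outside their common ridge only if one of the pairs (\ref{eq:glue}) which this fold identifies has been identified already. But each pair (\ref{eq:glue}) belongs to exactly one fold, and by Lemma~\ref{lem:paths} these pairs form a forest. Hence the two facets intersect in exactly their common ridge.

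It follows that $\X$ is a cube complex which is PL homeomorphic to $S$. Two of its diagonals with the same ends come from diagonals of $S$ with the same labels, and so they are equal by Lemmas~\ref{lem:paths} and~\ref{lem:pairs}. By Lemma~\ref{lem:diag} the complex is cubical.
\end{proof}

\begin{lemma}\label{lem:count}
The sphere $X=\X$ has $6qp+O(1)$ vertices, and
$$\lim_{p\to\infty}\frac{F_X(t)}{f_0(X)^2}=\Big(1-\frac1q\Big)\,\frac{1+2t}{6r}\,\big(f_K(t)-(1+t)^e-t^e\big).$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:paths}, the main vertices give $\sum_v6p_v=6qp+O(1)$ vertices of $X$. There are $O(1)$ extra vertices.

Consider the cubes of the $Y_\rho\times[0,L]$ whose type is neither $\sigma$ nor a subset of $\sigma'$. None of them is deleted, and by Lemma~\ref{lem:pairs} no two of them are identified. There are only $O(p)$ further cubes in $X$. Indeed, the caps, paddings and fans have $O(p)$ cubes. The cubes of type $\emptyset$ fall into $O(p)$ classes by Lemma~\ref{lem:paths}. Outside $O(p)$ layers, the cubes of types $\sigma$ and $\sigma'$ are deleted, and those of a type $\emptyset\neq\tau\subsetneq\sigma'$ are identified with cubes already counted. Therefore
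$$F_X(t)=N\cdot2q\cdot L\,(1+2t)\big(f_K(t)-(1+t)^e-t^e\big)+O(p).$$
It remains to substitute $N=(q-1)/r$ and $L=3p(p-2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Let $\kappa:=3\sum2^iu_i$. The case $\kappa=0$ is trivial. Otherwise, replacing $u$ by $u/\kappa$ and $n$ by $\lfloor\sqrt\kappa\,n\rfloor$, we may assume that $\kappa=1$.

By the theorem of Billera and Lee \cite{BL}, every $M$-sequence $(1,g_1,\ldots,g_m)$ is the $g$-vector of a simplicial $e$-polytope. For large $j$ we apply this to
$$g_i:=\lceil j(u_i-u_{i-1})+j^{1-1/(2e)}\rceil .$$
This is an $M$-sequence: Macaulay's upper bound for $g_{i+1}$ has order $g_i^{(i+1)/i}$, which grows faster than $j$. Choose two facets of the polytope. Above each of them stack $e$ vertices in succession, always onto a facet containing all the vertices stacked there so far. This produces two facets $\sigma,\sigma'$ of new vertices which are not joined by an edge, and it changes the face numbers by at most a constant depending on $d$. The boundary $K_j$ of the resulting polytope is thus admissible in Section~\ref{sec:constr}, and
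$$\frac{f_{K_j}(t)}{j}\longrightarrow\sum_iu_it^i(1+t)^{e-i},\qquad\qquad\frac{6r}{j}=\frac{3f_{K_j}(1)}{j}+o(1)\longrightarrow\kappa=1 .$$

Choosing first $j$ and then $q$ large, we bring the limit in Lemma~\ref{lem:count} arbitrarily close to the required polynomial. With $j$ and $q$ fixed, $p$ runs through an arithmetic progression. So for every large $n$ one of the spheres $\operatorname{X}(K_j,q,p)$ has between $n-O(1)$ and $n$ vertices. Letting $j$ and $q$ grow sufficiently slowly with $n$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ubt}]
The upper bound is Lemma~\ref{lem:upper}. For the lower bound, apply Theorem~\ref{thm:real} with $u_m=u_{e-m}=3^{2m-d}\,2^{-m}$ and all other $u_i=0$. The limit is
$$\Big(\frac{1+2t}{3}\Big)^{d-2m}\Big(\frac{t+t^2}{2}\Big)^m=\sum_k2^k\gamma_{d,k}t^k ,$$
which settles the case of the sphere. For general $M$, take a triangulation and subdivide each $d$-simplex into $d+1$ cubes, one at each vertex. The connected sum of this fixed complex with $X_n$ is cubical and homeomorphic to $M$, and its face numbers differ from those of $X_n$ by constants.
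\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nomax}]
By Theorem~\ref{thm:ubt}, a sphere with the largest number of facets has $(\gamma_{d,d}+o(1))n^2$ of them. By Lemma~\ref{lem:upper} it has $o(n^2)$ edges. On the other hand, Theorem~\ref{thm:real} with small $u_1=\ldots=u_{e-1}>0$ provides spheres with $(u_1/2+o(1))n^2$ edges.
\end{proof}

\end{document}
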